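\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathbb A}\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Generic almost periodic CMV operators]{Singular continuous spectrum of zero Hausdorff dimension for generic almost periodic CMV and Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over any minimal translation of an infinite compact group, a generic continuous sampling function produces CMV operators whose spectrum is a Cantor set of zero Hausdorff dimension and is purely singular continuous for almost every phase. This extends generic zero-measure spectrum from limit-periodic to all almost periodic coefficients, including quasi-periodic ones with any number of frequencies. We also determine exactly which Hausdorff measures of the spectrum vanish generically. The results apply to quantum walks and to discrete Schr\"odinger operators, where they settle a question recorded by Avila and Damanik. The main tool is a local construction that pins the moving eigenvalues of a family of operators near a finite set.
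\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A quantum walk on $\Z$ describes a particle with two spin states. At each step, a unitary coin attached to the current site acts on the spin, and the particle then moves left or right accordingly. The long-time behavior is governed by the spectral type of the update rule. Pure point spectrum keeps the walker confined, whereas continuous spectrum forces it out of every bounded region on average.

By \cite{CGMV}, such walks can be studied through \emph{CMV matrices}. Given a sequence $\alpha=(\alpha_n)_{n\in\Z}$ in the open unit disk $\D$, put $\rho_n=(1-|\alpha_n|^2)^{1/2}$ and
\[
\Theta_n=\begin{bmatrix}\overline{\alpha_n}&\rho_n\\ \rho_n&-\alpha_n\end{bmatrix},\qquad
\mathcal L=\bigoplus_j\Theta_{2j},\qquad \mathcal M=\bigoplus_j\Theta_{2j+1},\qquad \E_\alpha=\mathcal{LM},
\]
where $\Theta_n$ acts on $\ell^2(\{n,n+1\})$. These operators are the unitary counterparts of discrete Schr\"odinger operators.

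Fillman and Ong \cite{FO} proved that a generic limit-periodic CMV operator with additional phase factors has purely singular continuous spectrum on a Cantor set of zero Lebesgue measure, and that the Hausdorff dimension vanishes for a dense set. Their approach follows the Schr\"odinger results of Avila \cite{A} and Damanik, Fillman, and Luki\'c \cite{DFL}. Eichinger, Fillman, Gwaltney, and Luki\'c \cite{EFGL} later removed the phase factors. Fang, Damanik, and Guo \cite{FDG} obtained generic zero measure over subshifts satisfying the Boshernitzan condition. In all of these CMV results, the underlying phase space is totally disconnected.

Less is known for quasi-periodic coefficients, where the phase space is a torus. For a generic continuous sampling function, the spectrum is a Cantor set \cite{ABD,Jun} and the spectral type is singular continuous \cite{AD05,BD,FDG,O}. Zero measure is known for special critical models \cite{AK,FOZ} and for certain discontinuous sampling functions \cite{CDFG,DL}. In the Schr\"odinger setting, Avila and Damanik \cite{AD26} point out that it is not known whether zero measure is generic. Chaika, Damanik, Fillman, and Gohlke \cite{CDFG} ask whether even one continuous multi-frequency example exists. Indeed, typical large analytic multi-frequency potentials have an interval as their spectrum \cite{GSV}.

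In this paper we show that limit-periodicity is not needed. Zero Hausdorff dimension is generic over every infinite almost periodic hull, for CMV and Schr\"odinger operators alike.

The new difficulty is connectedness. Avila's method inserts barriers that confine the spectrum near the eigenvalues of finite boxes. Over a torus the boxes come in continuous families, so their eigenvalues sweep out intervals. We stop this motion by coupling each moving eigenvalue to an auxiliary one that moves in the opposite direction. The model is the matrix
\begin{equation}\label{eq:model}
\begin{bmatrix}\mu-g\sin^2\theta&g\sin\theta\cos\theta\\ g\sin\theta\cos\theta&\mu'+g\sin^2\theta\end{bmatrix},\qquad g=\mu-\mu',
\end{equation}
whose diagonal entries trade places while its eigenvalues stay at $\mu$ and $\mu'$. The auxiliary perturbations have further moving eigenvalues of their own. We order the energies so that these always fall among energies that have not yet been treated, and the process then ends after finitely many steps.

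\section{Results}

\subsection{Almost Periodic CMV Operators}
Let $\Omega$ be an infinite compact metrizable abelian group, and let $T$ be a minimal translation of $\Omega$. For $f\in C(\Omega,\D)$ and $\omega\in\Omega$, let $\E_{f,\omega}$ have the coefficients $\alpha_n=f(T^n\omega)$. Its spectrum $\Sigma_f$ does not depend on $\omega$. Cantor groups give limit-periodic sequences, and tori give quasi-periodic ones.

A \emph{gauge} is a nondecreasing function $h:(0,\infty)\to(0,\infty)$ with $h(0+)=0$. We write $\mathcal H^h$ for the associated Hausdorff measure.

\begin{theorem}\label{t:main}
Let $(\Omega,T)$ be as above, and let $h$ be a gauge.
\begin{enumerate}
\item[(a)] Suppose that
\begin{equation}\label{eq:gauge}
\liminf_{t\downarrow0}h(t)\log(1/t)=0.
\end{equation}
For Baire-generic $f\in C(\Omega,\D)$, the spectrum $\Sigma_f$ is a Cantor set of zero Hausdorff dimension with $\mathcal H^h(\Sigma_f)=0$. Moreover, $\E_{f,\omega}$ has purely singular continuous spectrum for $\omega=0$ and for Haar-almost every $\omega$.
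\item[(b)] If \eqref{eq:gauge} fails, then $\mathcal H^h(\Sigma_f)>0$ for every $f\in C(\Omega,\D)$.
\end{enumerate}
\end{theorem}

Part (b) is a quick consequence of the Craig--Simon bound, and it shows that (a) is optimal. For earlier results at this logarithmic threshold, see \cite{ALSZ,FO,KG}.

\begin{coro}\label{c:ap}
Give the space of almost periodic sequences with $\|\alpha\|_\infty<1$ the uniform metric. For generic $\alpha$, the operator $\E_\alpha$ has purely singular continuous spectrum on a Cantor set of zero Hausdorff dimension.
\end{coro}

\subsection{Quantum Walks}
A sequence $\alpha$ defines a walk on $\ell^2(\Z)\otimes\mathbb C^2$ by
\[
U\delta_n^+=\rho_n\delta_{n+1}^++\overline{\alpha_n}\delta_{n-1}^-,\qquad
U\delta_n^-=-\alpha_n\delta_{n+1}^++\rho_n\delta_{n-1}^-.
\]
Identify the states on even sites with $\ell^2(\Z)$ via $\delta_n^+\mapsto\delta_n$ and $\delta_n^-\mapsto\delta_{n+1}$, and do the same for odd sites. Then $U$ exchanges the two subspaces, acting by $\mathcal L$ and $\mathcal M$. Hence $U^2$ is unitarily equivalent to $\E_\alpha\oplus\E_\alpha$. Theorem~\ref{t:main} and the RAGE theorem \cite[Appendix~A]{FO} give the following.

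\begin{coro}
For generic $f\in C(\Omega,\D)$ and almost every $\omega$, the walk with $\alpha_n=f(T^n\omega)$ has purely singular continuous spectrum of zero Hausdorff dimension. In particular, every state leaves every bounded region in the time-averaged sense.
\end{coro}

\subsection{Schr\"odinger Operators}
\begin{theorem}\label{t:schr}
Theorem~\ref{t:main} also holds with $C(\Omega,\R)$ in place of $C(\Omega,\D)$, for the operators
\[
(H_{f,\omega}\psi)_n=\psi_{n+1}+\psi_{n-1}+f(T^n\omega)\psi_n.
\]
\end{theorem}

Taking $\Omega=\T^d$ answers both questions mentioned in the introduction. We do not address the companion question in \cite{AD26} about generic bounded potentials.

The paper is organized as follows. Section~\ref{s:prelim} collects facts about transfer matrices. Section~\ref{s:cantor} produces thin spectra over Cantor systems, in particular over a torus that has been cut open. Section~\ref{s:carriers} constructs the auxiliary eigenvalues, and Section~\ref{s:pin} uses them to pin moving eigenvalues. Section~\ref{s:final} closes the cuts and proves the theorems.

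\section{Transfer Matrices and Finite Perturbations}\label{s:prelim}

\subsection{Conventions and Standard Facts}
We treat both models together. The coefficient space $\A$ is $\D$ or $\R$, and $H_\alpha$ is the operator with coefficients $\alpha$. In the CMV case we write the spectral parameter as $e^{iE}$ and regard spectra as periodic subsets of $\R$. We denote the spectrum by $\sigma(\alpha)$, the rank of the spectral projection of a set $C$ by $N(\alpha,C)$, and the open $\eta$-neighborhood of $C$ by $B_\eta(C)$.

The coefficients of all our operators lie in a fixed compact subset of $\A$, on which constants may depend. Let $\EE=[0,2\pi]$ in the CMV case. In the Schr\"odinger case, let $\EE$ be a compact interval containing all the spectra. For $C\subseteq\R$, put
\[
|C|_h=\inf\Big\{\sum_j h(|I_j|): \text{the open intervals $I_j$ cover }C\cap\EE\Big\}.
\]
This \emph{content} is subadditive and has the same null sets in $\EE$ as $\mathcal H^h$. A \emph{multi-interval} is a finite union of disjoint nondegenerate compact intervals in the interior of $\EE$. We often use that small neighborhoods of a finite set have small content.

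The one-step transfer matrices for the two models are
\[
A(a,E)=\frac1{\sqrt{1-|a|^2}}\begin{bmatrix}1&-\overline a\\-a&1\end{bmatrix}\begin{bmatrix}e^{iE/2}&0\\0&e^{-iE/2}\end{bmatrix}
\quad\text{and}\quad
A(a,E)=\begin{bmatrix}E-a&-1\\1&0\end{bmatrix}.
\]
We identify $\mathrm{SU}(1,1)$ with $\mathrm{SL}(2,\R)$ by the usual unitary conjugation. A \emph{solution} is a sequence of vectors with $\varphi_{n+1}=A(\alpha_n,E)\varphi_n$. Solutions correspond to generalized eigenfunctions of comparable local size; see \cite{DFLY} for the CMV case.

Parametrize directions by $\R/\Z$, and lift the projective action to $\R$, continuously in $(a,E)$. Orient the plane so that the lifts are nondecreasing in $E$. Over two steps, their $E$-derivative is bounded below by a positive constant. The derivative of the projective action of $A$ at the direction of $\xi$ is $\|\xi\|^2/\|A\xi\|^2$. In the CMV case, directions are points $w\in\partial\D$, and the action is
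\begin{equation}\label{eq:mob}
\arg w\longmapsto \arg w+E-2\arg(1-ae^{iE}w).
\end{equation}

Let $(Z,T)$ be a minimal system on a compact metric space, and let $F\in C(Z,\A)$. We call $\beta(\zeta)=(F(T^n\zeta))_n$ the \emph{background}. We use the following standard facts; see \cite{DF,J} for Schr\"odinger operators and \cite{DFLY,GJ,S} for CMV matrices.
\begin{enumerate}
\item[(F1)] The set $\Sigma_F=\sigma(\beta(\zeta))$ is independent of $\zeta$, has no isolated points, and depends continuously on $F$ in the Hausdorff metric.
\item[(F2)] If $E\in\Sigma_F$, then some $\beta(\zeta)$ has a nontrivial bounded solution. Off $\Sigma_F$, the cocycle is uniformly hyperbolic. Its unstable and stable directions $u_n,s_n$ are analytic in $E$, their derivatives are continuous in $(\zeta,E)$, and $\partial_Eu_n>0>\partial_Es_n$.
\item[(F3)] Let $E\in\Sigma_F$ and $\delta>0$. Transport a lifted direction across $[-n,n)$ at the two energies $E\pm\delta$. The difference of the results tends to infinity with $n$. Indeed, up to a bounded error, it counts the eigenvalues of a finite truncation between these energies.
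\end{enumerate}

Off $\Sigma_F$, we lift $u_n$ and $s_n$ to orbits in $\R$ with $s_n<u_n<s_n+1$. A lifted background orbit in $(s_n+k,s_n+k+1)$ is attracted to $u_n+k$, and the corresponding solution grows. Both effects are uniform if the orbit starts a definite distance from the endpoints. The same holds in backward time, with $u$ and $s$ exchanged.

\subsection{Eigenvalues and Charge}
Let $E\notin\Sigma_F$, and let $\alpha-\beta(\zeta)$ be finitely supported. Let $u^\alpha$ and $s^\alpha$ be the lifted $\alpha$-orbits that agree with $u$ near $-\infty$ and with $s$ near $+\infty$, respectively. Put
\[
\Phi_n(\alpha,\zeta,E)=u_n^\alpha-s_n^\alpha .
\]
Then $E\in\sigma(\alpha)$ if and only if $\Phi_n\in\Z$, and in that case $E$ is a simple isolated eigenvalue. By monotonicity,
\begin{equation}\label{eq:mono}
\partial_E\Phi_n\ge c>0 .
\end{equation}
The integer $\lfloor\Phi_n\rfloor$ does not depend on $n$; we call it the \emph{charge}. We omit $n$ when it is immaterial. For perturbations supported within a fixed distance of $n$, and $E$ in a compact set off $\Sigma_F$, the derivative $\partial_E\Phi_n$ is also bounded above. The eigenvalues there are thus uniformly separated.

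The next lemma is a form of IMS localization.

\begin{lemma}\label{l:local}
For every $\eta>0$ there are $R,\delta>0$ with the following property. Suppose that $\Z$ is partitioned into intervals $\Lambda_j$, and that $|\alpha_n-\alpha^j_n|\le\delta$ whenever $\dist(n,\Lambda_j)\le R$. Then every closed set $C$ satisfies
\[
N(\alpha,C)\le\sum_jN(\alpha^j,B_\eta(C)).
\]
\end{lemma}

\begin{proof}
Take $R=r+5$ with $r$ a large integer, and let $\chi_j(n)^2=\#(\Lambda_j\cap[n-r,n+r])/(2r+1)$. Then $\mathcal J\psi=(\chi_j\psi)_j$ is an isometry, and $\sum_j|\chi_j(n+1)-\chi_j(n)|^2\le1/r$. Put $H'=\bigoplus_j H_{\alpha^j}$. The operators are banded, so $\|\mathcal JH_\alpha-H'\mathcal J\|=O(\delta+r^{-1/2})$.

The functions $k=(1-\dist(\cdot,C)/\eta)_+$ form an equicontinuous family. By approximation with (trigonometric) polynomials, $\|\mathcal Jk(H_\alpha)-k(H')\mathcal J\|<1$ for $r$ large and $\delta$ small, independently of $C$. Hence $k(H')\mathcal J$ is injective on the spectral subspace of $H_\alpha$ for $C$.
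\end{proof}

\begin{lemma}\label{l:add}
Let $K$ be compact and disjoint from $\Sigma_F$. Fix a compact family of pairs $(\zeta,v)$, with $v$ supported in a fixed finite interval and $\sigma(\beta(\zeta)+v)\cap K=\emptyset$. There are $L,\eta>0$ with the following property.

Form $\alpha$ by adding to $\beta(\zeta)$ the translates of perturbations $v_j$ to sites $n_j$, at mutual distances at least $L$, where each $(T^{n_j}\zeta,v_j)$ is in the family. Then $\sigma(\alpha)\cap B_\eta(K)=\emptyset$. For $E\in K$, the increment of any lifted $\alpha$-orbit from $0$ to $n$ is
\[
u_n-u_0+\sum_{0\le n_j<n}c_j+O(1),
\]
where $c_j$ is the charge of the $j$th perturbation alone.
\end{lemma}

\begin{proof}
The first claim follows from compactness and Lemma~\ref{l:local}. An orbit that enters the $j$th perturbation close to $u+k$ leaves it well inside $(s+k+c_j,s+k+c_j+1)$. It therefore reaches the next perturbation close to $u+k+c_j$. Finally, the increments of any two orbits differ by less than $1$.
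\end{proof}

We call $F$ \emph{balanced} at $E\notin\Sigma_F$ if, for some $\varrho$, the quantity $u_n-u_0-n\varrho$ is bounded in $n$ and $\zeta$. This property persists along any path $(F_t,E_t)$ with $E_t\notin\Sigma_{F_t}$, since $u_n$ then moves by an amount bounded uniformly in $n$.

\begin{lemma}\label{l:noflow}
Let $F$ be balanced at $E$. Suppose that $\dist(T^n\zeta^+,T^n\zeta^-)\to0$ as $|n|\to\infty$, and that $\beta(\zeta^+)-\beta(\zeta^-)$ is finitely supported. Then $\Phi_n(\alpha,\zeta^+,E)=\Phi_n(\alpha,\zeta^-,E)$ for every finite perturbation $\alpha$.
\end{lemma}

\begin{proof}
The continuous function $u_1-u_0-\varrho$ on $Z$ has bounded Birkhoff sums. By the Gottschalk--Hedlund theorem \cite{GH}, it is a continuous coboundary. Choose the lifts so that $u_n(\zeta^+)=u_n(\zeta^-)$ near $-\infty$. Then $u_n(\zeta^+)-u_n(\zeta^-)\to0$ as $n\to+\infty$. The lifts $s_n(\zeta^\pm)$, which agree modulo $1$ for large $n$, must therefore agree.
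\end{proof}

\subsection{Realizing Perturbations of the Cocycle}
Call a finite word of coefficients \emph{flexible} at $E$ if the map from words to transfer matrices is a submersion there. A word with a flexible subword is flexible.

In the Schr\"odinger case, direct computation shows that a word of length three is flexible unless its middle letter equals $E$. In that event the middle matrix is a rotation.

In the CMV case, a two-step matrix has the form $B_1B_0R$. Here $R$ is a fixed rotation, and $B_0,B_1$ range over the positive matrices $\exp\mathfrak p$ in $\mathrm{SU}(1,1)$. After translation, the range of the differential is the sum of the planes $B_1^{-1/2}\mathfrak pB_1^{1/2}$ and $B_0^{1/2}\mathfrak pB_0^{-1/2}$. These coincide only if $B_1^{1/2}B_0^{1/2}$ is unitary, that is, only if $B_1B_0=I$.

Thus, in both models, flexible words of length three are dense, and words that are not flexible have transfer matrices bounded independently of their length. This yields a variant of the projection lemma of \cite{ABD}.

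\begin{lemma}\label{l:realize}
Let $K$ be compact and disjoint from $\Sigma_F$. There are $\ell,C,\delta_0$ with the following property. Let $E\in K$, and let $B_n\in\mathrm{SL}(2,\R)$ satisfy $\|B_n-I\|\le\delta\le\delta_0$, with $B_n=I$ outside a finite interval. Then inserting $B_n$ at each site $n$ of $\beta(\zeta)$ has the same total effect, at the energy $E$, as a perturbation of the coefficients of size at most $C\delta$, supported within distance $\ell$ of that interval.

This perturbation is a smooth, translation-covariant function of $E$, the $B_n$, and the coefficients within distance $\ell$ of the interval.
\end{lemma}

\begin{proof}
By uniform hyperbolicity, all background words of some length $\ell$ are flexible at every $E\in K$. Apply the implicit function theorem in the directions orthogonal to the kernel of the differential. For $W$ near such a word and $B$ near $I$, this gives a word $\Psi(W,E,B)$ whose transfer matrix is $B$ times that of $W$. The map $\Psi$ is smooth, and $\Psi(W,E,I)=W$. For increasing $n$, apply $\Psi(\cdot,E,B_n)$ to the current word on $[n-\ell,n)$. Each coefficient is changed at most $\ell$ times, by $O(\delta)$ each time.
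\end{proof}

\section{Exponentially Thin Spectra over Cantor Systems}\label{s:cantor}

From now on, fix $f\in C(\Omega,\A)$ and $\varepsilon>0$, with $\|f\|_\infty+\varepsilon<1$ in the CMV case. Let $\pi:Z\to\Omega$ be a minimal extension. A function $F\in C(Z,\A)$ is \emph{allowed} if $\|F-f\circ\pi\|_\infty<\varepsilon$. A perturbation $\alpha$ of $\beta(\zeta)$ is \emph{allowed} if $\sup_n|\alpha_n-f(T^n\pi\zeta)|<\varepsilon$.

The next result adapts Avila's concatenation argument \cite{A}, in the quantitative form of \cite{DFL,FO}.

\begin{prop}\label{p:cantor}
Suppose that $Z$ is a Cantor set. There are $c,C>0$ such that, for every large $N$, some allowed $F$ has $\Sigma_F\cap\EE$ covered by $CN$ intervals of length $e^{-cN}$. If \eqref{eq:gauge} holds, then $|\Sigma_F|_h$ can be made arbitrarily small.
\end{prop}

\begin{proof}
We first build barriers. By density of flexible words and compactness, there is $\delta>0$ with the following property. For each $E_0\in\EE$ and each three-letter word $W$ with letters in $f(\Omega)$, there is a matrix $A$ such that every $BA$ with $\|B-I\|\le\delta$ is the transfer matrix at $E_0$ of a word within $\varepsilon/2$ of $W$.

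Take $\ell$ such matrices and a unit vector $\xi$. Put $\xi'=A_1\xi$ and $P=A_\ell\cdots A_2$. If $\|P\xi'\|\ge(1+\delta)^{-\ell/2}$, use each $B$ to stretch the current vector by the factor $1+\delta$. Otherwise, rotate $\xi'$ by the angle $\delta$. Preservation of area then gives an image of norm at least $\|\xi'\|^2\sin\delta/\|P\xi'\|$. For a fixed large $\ell$, the norm is at least tripled in both cases.

By iteration, any word in $f(\Omega)$ of length $3\ell n$ can be changed by at most $\varepsilon/2$ so that some solution at $E_0$ at least triples over each block of length $3\ell$. Each block has projective derivative at most $1/9$ at this solution, so it maps a small cone about the solution strictly into the next such cone. Hence there is $\delta'>0$, independent of $E_0$ and the word, such that for $|E-E_0|\le\delta'$ some solution at least doubles over each block. We call the modified word a \emph{barrier} for these $E$.

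Let $\varphi$ be a solution bounded by $1$ on a barrier. After $j$ blocks, let $p_j$ and $q_j$ be its components along and orthogonal to the growing solution. Then $|q_j|\le2^{-j}$ and $|p_j|\le\frac12|p_{j+1}|+C|q_j|$. Therefore $\varphi=O(2^{-n/2})$ at the middle of the barrier.

Choose a finite $\delta'$-net in $\EE$. Choose also a finite set $\Omega'\subset\Omega$ such that every sequence $f(T^n\omega)$ is uniformly within $\varepsilon/4$ of one with $\omega\in\Omega'$. For $\omega\in\Omega'$, modify the initial words of lengths $N$ and $N+1$ of $f(T^n\omega)$ to contain, for each point of the net, a barrier of length comparable to $N$. The number of words obtained is bounded independently of $N$.

Since $Z$ is a minimal Cantor system, it has a partition into clopen towers of heights $N$ and $N+1$: subdivide towers of height at least $N^2$. Refine the bases, and write a suitable one of our words along each tower. This defines an allowed $F$.

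Let $E\in\Sigma_F\cap\EE$. By (F2), some $\beta(\zeta)$ has a solution with supremum $1$. Choose a word on which its norm exceeds $1/2$. The solution is exponentially small in $N$ somewhere in each neighboring word. Cutting it off there shows that $E$ is within $e^{-cN}$ of an eigenvalue of a unitary or self-adjoint truncation to these three words. There are $O(N)$ such eigenvalues in all.

For the last claim, choose a small $t$ for which $h(t)\log(1/t)$ is small, and take $N=\lceil c^{-1}\log(2/t)\rceil$.
\end{proof}

\section{Movable Eigenvalues}\label{s:carriers}

Until Section~\ref{ss:proofs}, assume that $\Omega=\T^d\times\Gamma$, where $d\ge1$ and $\Gamma$ is finite cyclic. The frequencies $\vartheta_1,\dots,\vartheta_d\in(0,1)$ of $T$ are irrational. Let $X_j$ be the Sturmian system obtained by splitting each point of $\Z\vartheta_j\subset\T$ into a left and a right copy. Put
\[
Z_i=\T^i\times X_{i+1}\times\dots\times X_d\times\Gamma,\qquad 0\le i\le d.
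\]
Then $Z_0$ is a Cantor set and $Z_d=\Omega$. Orbits are uniformly distributed in boxes, so each $Z_i$ is minimal and uniquely ergodic.

Fix $\omega_0\in\Omega$ whose $j$th coordinate avoids $\Z\vartheta_j$ for every $j$. It has a unique preimage in each $Z_i$, which we denote by $\zeta_0$.

\subsection{Accessible Energies}
Let $O$ be the set of $E$ with the following property: there are two words on some interval $[-n,n)$, both at distance less than $\varepsilon$ from $(f(T^k\omega_0))_k$, whose lifted transfer maps differ by more than $3$ at some point. The maps then differ by more than $2$ at every point. The set $O$ is open.

\begin{lemma}\label{l:O}
There is a finite union of intervals $O'\subseteq O$ that contains $\Sigma_{f'}\cap\EE$ for every allowed $f'\in C(\Omega,\A)$.
\end{lemma}

\begin{proof}
Along a single orbit of directions, a change of $E$ by $\delta$ can be imitated by changing each coefficient by $O(\delta)$. This is clear for Schr\"odinger operators, and it follows from \eqref{eq:mob} for CMV matrices. Hence (F3) gives $\Sigma_{f'}\subseteq O$.

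Along the segment from $f$ to $f'$, the spectrum moves continuously inside $O$. It therefore stays in the components of $O$ that meet $\Sigma_f$. By compactness there are finitely many of these, modulo $2\pi$ in the CMV case.
\end{proof}

\subsection{Ordering the Energies}
Let $F$ be allowed on some $Z_i$, and write $\beta^0=\beta(\zeta_0)$.

\begin{lemma}\label{l:stair}
Let $K_0\subseteq O\setminus\Sigma_F$ be a multi-interval. There are a multi-interval $K\subseteq K_0$, with $|K_0\setminus K|_h$ as small as we wish, and a $C^1$ path $v(t)$, $0\le t\le1$, of perturbations supported in a fixed interval $[-r,r)$, with the following properties.
\begin{enumerate}
\item[(a)] We have $v(0)=0$, and each $\beta^0+v(t)$ is allowed.
\item[(b)] Each $E\in K$ is an eigenvalue of some $\beta^0+v(t)$. The first such time $\tau(E)\in(0,1)$ is continuous in $E$, and $\partial_t\Phi\neq0$ at that time.
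\item[(c)] At time $\tau(E)$, the only eigenvalue in $K$ is $E$. In particular, $\tau$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the convex set of finitely supported $v$ for which $\beta^0+v$ is allowed. For $E\in K_0$, the definition of $O$ provides $v\in\mathcal V$ with $\Phi\notin[0,1]$. This condition is open in $E$. Since $\Phi\in(0,1)$ at $v=0$, the energy $E$ is an eigenvalue somewhere on every path from $0$ to $v$. By compactness, there is a finite set $\mathcal V_0\subset\mathcal V$ such that any path from $0$ through all points of $\mathcal V_0$ produces every $E\in K_0$ as an eigenvalue.

Fix $v_*\in\mathcal V$, and let $E_1,\dots,E_k$ be its eigenvalues in $K_0$. On a small uniform ball about $v_*$, these continue to functions $\lambda_1,\dots,\lambda_k$, and there are no other eigenvalues in $K_0$. The $\lambda_i$ are real-analytic in any finite set of coefficients.

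\emph{Claim: the differentials $d\lambda_i$ are linearly independent at some point of the ball.} (For Schr\"odinger operators, a stronger result of this kind, also based on constant words, appears in \cite{AD26}.)

Choose $n_j\to\infty$ with $T^{n_j}\zeta_0\to\zeta$, and let $w_i=s_0(\zeta,E_i)$. Pull $w_i$ back through a word $W$ of length $\ell$ at the energy $E_i$. Let $G_i(W)$ be the gradient of the resulting direction with respect to $W$. We first find one word for which the $G_i$ are independent.

In the CMV case, take $W=0$ and $\ell=k$. By \eqref{eq:mob}, a relation $\sum c_iG_i=0$ says that $\sum_ic_iw_iz_i^{-n}=0$ for $0\le n<k$, where $z_i$ is the point of $\partial\D$ corresponding to $E_i$. Hence $c=0$.

In the Schr\"odinger case, $G_i$ is proportional to the sequence of squares of the corresponding scalar solution. Take a very negative constant word for which no $w_i$ is an eigendirection. The solutions then grow at distinct exponential rates, which gives independence for large $\ell$.

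By analyticity, the $G_i$ are independent for a dense set of $W$. Choose such a $W$ close to the word of $\beta(\zeta)$ on $[-\ell,0)$, and write it into $\beta^0+v_*$ on $[n_j-\ell,n_j)$. As $j\to\infty$, we have $\lambda_i\to E_i$, because the old eigenfunctions decay. The stable directions at $n_j$ then tend to $w_i$. Since $\partial_W\lambda_i=-\partial_W\Phi/\partial_E\Phi$, with $\Phi$ evaluated at $n_j-\ell$, the claim follows.

Call $v$ \emph{regular} if its eigenvalues in $K_0$ have independent differentials. Any two points of the ball can be joined by two segments through the point given by the claim. By analyticity, these segments contain only finitely many irregular points. By compactness, there is thus a polygonal path from $0$ through $\mathcal V_0$ with only finitely many irregular points.

Keep short pieces of this path around the irregular points. Along them, the eigenvalues in $K_0$ stay in a finite union $\mathcal N$ of open intervals of small content. Near any other point of the path, the $\lambda_i$ are part of a coordinate system on a box in a finite-dimensional space of perturbations. We may therefore replace the rest of the path by finitely many steps, each of which moves a single coordinate, while still visiting $\mathcal V_0$. Parametrize the result in a $C^1$ way, with nonzero speed inside each step.

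Remove from $K_0$ the set $\mathcal N$ and small neighborhoods of the finitely many eigenvalues that occur at the ends of steps. Discarding any isolated points leaves a multi-interval $K$. During a step, at most one eigenvalue can meet $K$. It moves with nonzero speed, and it starts and ends outside $K$. It therefore crosses the whole of any component that it meets. This proves (b) and (c).
\end{proof}

\subsection{Carriers}
We now make these eigenvalues available at any position. Let $\kappa:\Omega\to[0,1]$ be continuous, supported in a small neighborhood of $\omega_0$, and equal to $1$ near $\omega_0$. Let $\chi:\R\to[0,1]$ be continuous, compactly supported, and equal to $1$ on a long interval. For $y\in\R$, set
\[
b(\zeta,y,t)=\beta(\zeta)+\sum_n v(c_nt)_{\,\cdot\,-n},\qquad c_n=\kappa(T^n\pi\zeta)\chi(n-y).
\]
We call $n$ a \emph{marked site} if $c_n>0$. As the support of $\kappa$ shrinks, the marked sites become far apart, and $T^n\zeta$ approaches $\zeta_0$ at each of them. In particular, $b$ is allowed. Given $\kappa$, minimality lets us choose $\chi$ so that some $c_n$ always equals $1$.

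\begin{lemma}\label{l:carrier}
If the support of $\kappa$ is small enough, then for every $\zeta$, $y$, and $E\in K$ there is a first time $t(\zeta,y,E)$ at which $E$ is an eigenvalue of $b(\zeta,y,t)$. This time is continuous in its arguments, and $\partial_t\Phi\ne0$ there. Moreover, there is $\Delta>0$ such that, at this time, no other eigenvalue $E'\in K$ satisfies $\tau(E')\ge\tau(E)-\Delta$.
\end{lemma}

We call the resulting perturbation a \emph{carrier} of energy $E$ at position $y$.

\begin{proof}
Choose $\delta>0$ so that $\tau+\delta\le1$ and, for every $E\in K$, the time $\tau(E)$ is the only one in $[0,\tau(E)+\delta]$ at which $E\in\sigma(\beta^0+v(t))$. We also require the $\tau$-images of distinct components of $K$ to be more than $2\delta$ apart. Assume that $\partial_t\Phi>0$ in Lemma~\ref{l:stair}(b); the other sign is symmetric.

\emph{Existence.} For $\beta^0+v(t)$, there is $c>0$ with $\Phi_r\ge c$ on $[0,\tau(E)+\delta]$ and $\Phi_r\ge1+c$ at the right endpoint. Follow the orbit $u^b$ for $t=\tau(E)+\delta$. By attraction, it reaches each marked site above $u-o(1)$, where $o(1)$ refers to the shrinking support of $\kappa$. After a site with $c_n=1$, it reaches each later marked site above $u+1-o(1)$. Thus $\Phi>1$ at this $t$, and $E$ was an eigenvalue earlier.

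\emph{Transversality.} Let $E$ be an eigenvalue at a time $t\le\tau(E)+\delta$, with decaying solution $\varphi$. Fix a small $\eta>0$. Call a marked site $n$ a \emph{peak} if the direction of $\varphi$ is $\eta$-close to $u$ at $n-r$ and $\eta$-close to $s$ at $n+r$. For $k$ far to the right, the chain rule gives
\begin{equation}\label{eq:chain}
\|\varphi_k\|^2\,\partial_t\Phi_k=\sum_n c_n\,d_n\,\|\varphi_{n+r}\|^2 .
\end{equation}
Here $d_n$ is the derivative of the direction leaving the site $n$ with respect to the path parameter at that site. The $d_n$ are bounded. At a peak, $c_nt$ must be close to $\tau(E)$, so $c_nd_n$ is bounded below by a positive constant.

If $n$ is not a peak, hyperbolicity makes the weight $\|\varphi_{n+r}\|^2$ at least $M$ times larger at a neighboring marked site, where $M\to\infty$ as the support of $\kappa$ shrinks. The required neighbor exists, because the direction is exactly $u$ before the first marked site and exactly $s$ after the last. Following such neighbors leads to a peak without a change of direction. So the total weight of the other sites is at most $2/(M-1)$ times that of the peaks.

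Hence \eqref{eq:chain} is positive, and the first time is continuous. Since a peak exists, we also get $|t(\zeta,y,E)-\tau(E)|\le\delta$.

\emph{Ordering.} By implicit differentiation, $t(\zeta,y,\cdot)$ and $\tau$ are strictly monotone in the same sense on each component of $K$. By the choice of $\delta$, they induce the same order on all of $K$. Therefore no $E'$ with $\tau(E')>\tau(E)$ is an eigenvalue at time $t(\zeta,y,E)$. The carriers form a compact family up to translation, and their eigenvalues near $K$ are uniformly separated. Since $\tau$ is injective, this yields $\Delta$.
\end{proof}

\section{Pinning Eigenvalues}\label{s:pin}

Let $Z=Z_{i-1}$, where $1\le i\le d$. A \emph{cut pair} consists of two points $\zeta^\pm\in Z$ whose $i$th coordinates are the two copies of $0$ and whose other coordinates agree. The nontrivial fibers of $Z_{i-1}\to Z_i$ are the iterates of cut pairs. Moreover, $\dist(T^n\zeta^+,T^n\zeta^-)\to0$ as $|n|\to\infty$, uniformly over cut pairs.

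In this section, $F$ is allowed and depends on the $i$th coordinate only through a finite clopen partition of $X_i$. Thus $\beta(\zeta^+)-\beta(\zeta^-)$ is supported in a fixed finite interval. We take $K$, $\tau$, and $\Delta$ from Section~\ref{s:carriers}, and we assume that $F$ is balanced on $K$.

An object depending on $p=(\zeta,x)\in Z\times\R$ is \emph{consistent} if it is continuous, is translation-covariant under $(\zeta,x)\mapsto(T\zeta,x-1)$, and takes the same value at $(\zeta^+,0)$ and $(\zeta^-,0)$ for every cut pair. A \emph{patch} of radius $R\in\mathbb N$ is a consistent family of allowed sequences $a(p)$ with $a_n(p)=\beta_n(\zeta)$ for $|n-x|\ge R$.

Patches exist. If $\chi_0$ is a cutoff equal to $1$ on a long interval about $0$, then
\begin{equation}\label{eq:patch0}
a_n(p)=(1-\chi_0(n-x))F(T^n\zeta)+\chi_0(n-x)f(T^n\pi\zeta)
\end{equation}
is one. A patch repairs the discontinuity of $F$ across a cut, but it may create eigenvalues in $K$. Our goal is to remove almost all of them.

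\begin{prop}\label{p:patch}
There are a multi-interval $K'\subseteq K$, with $|K\setminus K'|_h$ as small as we wish, and a patch $a$ such that $\sigma(a(p))\cap K'=\emptyset$ for all $p$.
\end{prop}

\subsection{Coupling Two Eigenvalues}
Fix a patch $a$ of radius $R$. We will add carriers to its right. There, the stable direction of the background is consistent, but the unstable direction need not be. We first find a substitute for it.

For $E\in K$, let $\psi$ be the background solution in the stable direction. Put
\[
w(y,E)=\int_y^\infty\|\psi_{\lfloor t\rfloor}(E)\|^2\,dt .
\]
Uniform hyperbolicity and (F2) give
\begin{equation}\label{eq:w}
w(y,E)\asymp\|\psi_{\lfloor y\rfloor}\|^2,\qquad -\partial_y\log w\asymp1,\qquad
\Big|\partial_E\log\frac{\|\psi_n\|^2}{w(y,E)}\Big|\le C(1+|n-y|).
\end{equation}

For $k\in\Z$, take the background solution that has Wronskian $1$ with $\psi$ and is orthogonal to $\psi$ at $k$. Interpolate these solutions linearly in $k$, and let $\hat\psi$ be the result at $k=x+R$. Its direction $\hat u_n$ is consistent for $n\ge x+R$. Normalize $\psi$ by $w(x+R,E)=1$ for the moment. Then $\hat\psi$ differs from a solution in the unstable direction by $c(E)\psi$, with $c$ bounded in $C^2$. Hence $\hat u_n-u_n\to0$ in $C^2(K)$ as $n-x-R\to\infty$, uniformly in $p$ and $R$.

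For $y-x-R$ large, define the \emph{adapted carrier} of energy $E$ by stopping $b(\zeta,y,t)$ at the first time at which it sends $\hat u$ to $s$ at the energy $E$. By the transversality in Lemma~\ref{l:carrier}, this time exists and is continuous. The perturbation is consistent, and it approaches the true carrier uniformly as $y-x-R\to\infty$.

We now realize \eqref{eq:model} exactly. Let $\mu'<\mu$ lie in one component of $K$, let $0<\theta<\pi/2$, and put
\[
g=\mu-\mu',\qquad b_1=\mu-g\sin^2\theta,\qquad b_2=\mu'+g\sin^2\theta,\qquad\gamma=g\sin\theta\cos\theta .
\]
We consider a \emph{left object} of one of two kinds.
\begin{enumerate}
\item[(A)] An adapted carrier of energy $b_1$ at a position $y$, with $y-x-R$ larger than a fixed constant. Its incoming direction is $\hat u$.
\item[(B)] The patch $a(p)$, when $b_1$ is one of its eigenvalues. Its incoming direction is $u$, and we set $y=x+R$.
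\end{enumerate}
Define $m$ and $D$ by
\[
w(m,\mu)=\gamma\, w(y,\mu),\qquad w(y+D,\mu)=\gamma^2w(y,\mu).
\]
Both $m-y$ and $y+D-m$ are comparable to $\log(1/\gamma)$. Place an adapted carrier of energy $b_2$ at $y+D$.

\begin{lemma}\label{l:pair}
For every $\delta>0$ there are $M,g_0>0$ with the following property. If $g\le g_0$, there is a perturbation of size at most $\delta$, supported in $[m-M,m+M]$, after whose addition the incoming direction is sent to $s$ at both energies $\mu$ and $\mu'$. This \emph{corrector} is consistent, and it is continuous in $\theta$ and $y$. In case {\rm(A)}, the constants do not depend on the patch.
\end{lemma}

\begin{proof}
Normalize $\psi$ by $w(m,E)=1$, and give the direction of $\hat\psi_n+\xi\psi_n$ the coordinate $\xi\in\R\cup\{\infty\}$. This coordinate is constant along background orbits, and
\begin{equation}\label{eq:xi}
\xi=\|\psi_n\|^{-2}\big(\cot\angle(s_n,\cdot\,)-\cot\angle(s_n,\hat u_n)\big).
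\end{equation}
Let $\xi^L(E)$ be the coordinate of the incoming direction after it has passed the left object. Let $\xi^R(E)$ be the coordinate of the direction that the right carrier sends to $s$.

At the right edge of the left object, the angle from $s$ to the first of these directions vanishes at $b_1$. Its $E$-derivative lies between two positive constants, and its second derivative is bounded. At the left edge of the right carrier, the angle from the second direction to $\hat u$ has the same properties at $b_2$. By \eqref{eq:w}, the values of $\|\psi_n(\mu)\|^2$ at these two edges are comparable to $\gamma^{-1}$ and $\gamma$. They change by a factor $\gamma^{O(g)}$ as $E$ varies in $[\mu',\mu]$. For $E\in\{\mu',\mu\}$, formula \eqref{eq:xi} therefore gives
\[
\xi^L(E)=c_1\frac{\gamma}{E-b_1}\,\gamma^{O(g)},\qquad
\xi^R(E)=c_2\frac{E-b_2}{\gamma}\,\gamma^{O(g)}.
\]
We define $c_1,c_2$ by requiring the error factors to equal $1$ at $E=\mu$. These numbers lie between two positive constants, and
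\begin{align*}
\xi^L(\mu)&=c_1\cot\theta, & \xi^L(\mu')&=-c_1\gamma^{O(g)}\tan\theta,\\
\xi^R(\mu)&=c_2\cot\theta, & \xi^R(\mu')&=-c_2\gamma^{O(g)}\tan\theta .
\end{align*}
Note that $\gamma^{O(g)}=g^{O(g)}(\sin\theta\cos\theta)^{O(g)}$. Hence, as $g\to0$, the points in the right column approach $-c_1\tan\theta$ and $-c_2\tan\theta$ in the projective line, uniformly in $\theta$.

We now insert matrices, written in the basis $(\psi_n,\hat\psi_n)$ at the energy $\mu$. At the site $n$, insert the positive diagonal matrix that multiplies $\xi$ by
\[
(c_2/c_1)^{|[n,n+1]\cap[m-M',m]|/M'}.
\]
The angle between $s$ and $\hat u$ is bounded below, so these matrices are $I+O(1/M')$. Next, let $\mathbf e$ be a unit coordinate vector representing $\xi^R(\mu)$, and let $P_t=I+t\,\mathbf e(\mathbf e^\perp)^{\mathsf T}$. At the site $n$, insert $P_{t_n}$, where $t_n=t\,|[n,n+1]\cap[m+1,m+2]|$.

Fix $M'$ large and $t_0$ small. For $|t|\le t_0$, Lemma~\ref{l:realize} realizes these insertions at the energy $\mu$ by a perturbation of size at most $\delta$. It is supported within a fixed distance $M$ of $m$, so for small $g$ it lies between the two objects.

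At $\mu$, this perturbation acts by $\xi\mapsto P_t(c_2\xi/c_1)$, which sends $\xi^L(\mu)$ to $\xi^R(\mu)$ for every $t$. At $\mu'$, its action and the $t$-derivative of its action differ from these by $O(g)$, since $M$ is fixed. The mismatch at $\mu'$ therefore tends to zero with $g$ when $t=0$.

The point $-c_2\tan\theta$ is uniformly separated from the fixed point $c_2\cot\theta$ of $P_t$. Hence the $t$-derivative of the mismatch is bounded away from zero on $[-t_0,t_0]$. For small $g$, the mismatch thus vanishes at a unique $t\in(-t_0,t_0)$, which depends continuously on the data. All the data used are consistent, and so is the corrector.
\end{proof}

\subsection{Clearing a Short Interval}
Let $I\subseteq K$ be a closed interval with $\operatorname{diam}\tau(I)\le\Delta$, and put
\[
S=\{E\in K:\tau(E)\ge\min\tau(I)\}.
\]
By Lemma~\ref{l:carrier} and compactness, there is $\eta_0>0$ such that $B_{3\eta_0}(S)$ misses $\Sigma_F$ and contains exactly one eigenvalue of each carrier with energy in $I$.

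Fix a small corrector size $\delta$, and then a small $g_0$ as in case (A). By Lemma~\ref{l:local}, we may arrange the following eigenvalue counts in $B_{2\eta_0}(S)$, for adapted carriers far from the patch:
\begin{equation}\label{eq:counts}
\begin{array}{ll}
\text{the background with a perturbation of size at most $\delta$:}&\text{none,}\\
\text{one adapted carrier with energy in $I$:}&\text{one,}\\
\text{a corrected pair of type (A), with $\mu,\mu'\in I$:}&\text{at most two.}
\end{array}
\end{equation}
We also take $\delta<\varepsilon-\|F-f\circ\pi\|_\infty$, so that correctors are allowed. None of $\eta_0,\delta,g_0$ depends on the patch.

\begin{lemma}\label{l:absorb}
Let $J=[E_0,E_1]\subseteq I$ satisfy $0<|J|\le g_0$. Let $a$ be a patch such that each $a(p)$ has at most one eigenvalue in $J$. For every small $\eta>0$ there is a finite set $Q\subset J$ such that, for every $\eta'>0$, some patch $a'$ satisfies the following for all $p$.
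\begin{enumerate}
\item[(i)] $\sigma(a'(p))\cap J\subseteq B_{\eta'}(Q)$.
\item[(ii)] $N(a'(p),C)\le N(a(p),B_\eta(C))$ for every closed $C\subseteq S$ with $\dist(C,J)\ge2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, we may take $\eta<\eta_0$ so small that each $a(p)$ has at most one eigenvalue in $B_\eta(J)$. Let $Q$ be an equally spaced grid in $J$ that contains both endpoints. Its mesh $g$ will be small, depending on $a$ and $\eta$; in particular, Lemma~\ref{l:pair} will apply in case (B). After $g$, we choose a large $L$.

\emph{Step 1: A parameter for the moving eigenvalue.} Put
\[
\Lambda(p)=\int_J\lfloor\Phi(a(p),\zeta,E)\rfloor\,dE .
\]
This function is bounded and continuous, and it is consistent by Lemma~\ref{l:noflow}. If $a(p)$ has the eigenvalue $\lambda\in J$, then $\Lambda\equiv E_1-\lambda$ modulo $|J|$. If it has no eigenvalue in $J$, then $\Lambda\in|J|\Z$.

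For $j\in\Z$, let $\mu_j\in Q\setminus\{E_0\}$ be congruent to $E_1-jg$ modulo $|J|$. Whenever
\begin{equation}\label{eq:cell}
\Lambda(p)=jg+g\sin^2\theta,\qquad 0<\theta<\pi/2,
\end{equation}
the patch has the eigenvalue $\mu_j-g\sin^2\theta$. Choose $k$ with $|\Lambda|<(k-1)g$.

\emph{Step 2: The construction.} We add a row of $2k$ adapted carriers, at positions $y_1<\dots<y_{2k}$ to the right of $y_0=x+R$. Each link between consecutive objects is idle or active, and at most one link is active at a time.

An \emph{idle} link has length $L$ and no corrector. An \emph{active} link joins objects with energies $b_1,b_2$ as in Lemma~\ref{l:pair}. It has length $\min(D,L)$, and it carries the corrector multiplied by $\min(1,(L-D)_+)$. We call it \emph{fully active} if $D\le L-1$. Since $D\to\infty$ uniformly as $\theta$ tends to $0$ or $\pi/2$, an active link turns continuously into an idle one near these values.

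Two neighboring carriers with distinct energies in $Q$ can now be exchanged continuously. Activate their link, using case (A), and let $\theta$ run through $[0,\pi/2]$ in the appropriate direction. For equal energies there is nothing to do. Thus carriers with energies in $Q$ can be rearranged in any order.

Label the carriers by $-k\le j<k$. Give carrier $j$ the energy
\[
\mu_j-g+\min\big(g,(\Lambda-jg)_+\big).
\]
In the range \eqref{eq:cell}, put carrier $j$ first and the others in increasing order of their labels. Activate the link between the patch and carrier $j$, using case (B) with $\mu=\mu_j$ and $\mu'=\mu_j-g$. All other carriers then have energies in $Q$.

This rule changes the order discontinuously when $\Lambda\in g\Z$. Choose $\epsilon_1\in(0,e^{-L})$ so small that the first link has $D\ge L$ whenever $0<\dist(\Lambda,g\Z)\le\epsilon_1$. On each interval $[jg-\epsilon_1,jg+\epsilon_1]$, keep the first link idle and replace the rule by three successive motions, parametrized by $\Lambda$. First, move the energy of the first carrier to the nearest point of $Q$. Second, perform exchanges to reach the next order. Third, move the energy of the new first carrier to its value at $jg+\epsilon_1$.

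The resulting family $a'$ is consistent and has bounded radius. Its constituents have disjoint supports, so it is allowed. Hence $a'$ is a patch.

\emph{Step 3: The spectrum.} Here $o(1)$ refers to $L\to\infty$ with $g$ fixed. Split the perturbation into pieces. The two objects and the corrector of a fully active link form one piece. Every other object or partial corrector is a piece by itself. The distances between pieces tend to infinity with $L$. We examine each piece alone on the background $\beta(\zeta)$.

\begin{itemize}
\item A partial corrector has no spectrum in $B_{2\eta_0}(S)$, by \eqref{eq:counts}.
\item An active link that is not fully active has $\gamma=o(1)$. Hence the one eigenvalue of a lone carrier in $B_{2\eta_0}(S)$ is within $o(1)$ of $Q$. So is the eigenvalue of the lone patch in $J$, if there is one.
\item A fully active pair of carriers sends $\hat u$ to $s$ at two distinct energies in $Q$. At its location, $\hat u-u=o(1)$. By \eqref{eq:mono}, it has an eigenvalue within $o(1)$ of each of these energies. By \eqref{eq:counts}, it has no others in $B_{2\eta_0}(S)$.
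\item The patch with a fully active first link has $\mu_j$ and $\mu_j-g$ as exact eigenvalues. Its three constituents move apart as $g\to0$. For small $g$, Lemma~\ref{l:local} therefore shows that it has at most two eigenvalues in $J$.
\end{itemize}

For large $L$, no piece has spectrum in $J\setminus B_{\eta'/2}(Q)$. Since the endpoints of $J$ lie in $Q$, Lemma~\ref{l:local} applied to $J\setminus B_{\eta'}(Q)$ gives (i).

For (ii), split the last kind of piece into its three constituents. If $g$ is small and $L$ is large, all the pieces are far enough apart to apply Lemma~\ref{l:local} with accuracy $\eta$. Except for the patch, the spectrum of each piece in $B_{2\eta_0}(S)$ lies in $B_\eta(J)$, and hence misses $B_\eta(C)$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:patch}]
Divide $K$ into finitely many closed intervals $I$ with disjoint interiors and $\operatorname{diam}\tau(I)\le\Delta$. We treat them in decreasing order of $\tau$, starting from the patch \eqref{eq:patch0}. We maintain a multi-interval $C$, initially empty, that is free of spectrum of the current patch. When we come to $I$, the set $C$ lies in the interiors of earlier intervals, so $C\subseteq S\setminus I$.

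The eigenvalues of the current patch in $K$ are uniformly separated. Hence we can choose disjoint closed intervals $J_1,\dots,J_n$ in the interior of $I$, each of length at most $g_0$ and each containing at most one eigenvalue of every $a(p)$. We obtain them by removing small neighborhoods of finitely many points, so they cover $I$ up to arbitrarily small content.

Apply Lemma~\ref{l:absorb} to $J_1,\dots,J_n$ in turn. At each step, take $\eta$ so small that (ii) keeps $C$ free of spectrum and leaves at most one eigenvalue in each remaining interval. Then adjoin $J_l\setminus B_{\eta'}(Q)$ to $C$, where $J_l$ is the current interval. Since $\eta'$ is chosen after $Q$, the content lost is arbitrarily small. The final set $C$ is the required $K'$.
\end{proof}

\section{Almost Periodic Operators with Zero-Dimensional Cantor Spectrum}\label{s:final}

\subsection{Closing the Cuts}
We first arrange that the background on $Z_0$ is balanced. The tower argument is of the kind used by Glasner and Weiss \cite{GW}.

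\begin{lemma}\label{l:balance}
Let $F$ be allowed on $Z_0$, and let $K_0\subseteq O\setminus\Sigma_F$ be a multi-interval. There are a multi-interval $K\subseteq K_0$, with $|K_0\setminus K|_h$ as small as we wish, and an allowed $F'$ on $Z_0$ that has no spectrum in $K$ and is balanced on $K$.
\end{lemma}

\begin{proof}
Take $K$ and $v$ from Lemma~\ref{l:stair}, and list the components $J_1,\dots,J_k$ of $K$ in increasing order of $\tau$. Let $v_j=v(t_j)$, with $t_j$ slightly larger than $\max\tau(J_j)$. Then $\beta^0+v_j$ has no eigenvalue in $K$. Its charge $c_{jl}$ on $J_l$ satisfies $c_{jj}=\pm1$, and $c_{jl}=0$ for $l>j$.

These properties persist for $\beta(\zeta)+v_j$ when $\zeta$ lies in a small clopen neighborhood $U$ of $\zeta_0$. Given disjoint clopen sets $V_j\subseteq U$, define $F'$ by inserting $v_j$ at each visit to $V_j$. If $U$ is small, then $F'$ is allowed and Lemma~\ref{l:add} applies. In particular, $\Sigma_{F'}\cap K=\emptyset$.

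Fix $E_l\in J_l$. Since $Z_0$ is totally disconnected, the unstable direction of $F$ at $E_l$ has a continuous real lift on $Z_0$. Hence there is $\nu_l\in C(Z_0,\Z)$ whose Birkhoff sums are $u_n-u_0+O(1)$. By Lemma~\ref{l:add}, it suffices to choose the $V_j$ so that each function
\[
\nu_l+\sum_{j\ge l}c_{jl}1_{V_j}
\]
has Birkhoff sums at bounded distance from a linear function of $n$.

Choose $V_k,\dots,V_1$ in this order. At stage $l$, put
\[
\nu=\nu_l+\sum_{j>l}c_{jl}1_{V_j},\qquad U'=U\setminus\bigcup_{j>l}V_j,
\]
and let $\mathbb P$ be the invariant measure. Consider the functions $\nu'=k_1+k_21_{[0,\vartheta_1)}$ of the first coordinate, with $k_1,k_2\in\Z$. They are continuous on $Z_0$. Their Birkhoff sums are $n(k_1+k_2\vartheta_1)+O(1)$, and their means are dense in $\R$. Choose one with
\[
0<c_{ll}\int(\nu'-\nu)\,d\mathbb P<\mathbb P(U').
\]

Partition $Z_0$ into very tall clopen towers, on whose levels $\nu$, $\nu'$, and $1_{U'}$ are constant. By unique ergodicity, the sum of $c_{ll}(\nu'-\nu)$ along each tower is a positive integer smaller than the number of its levels in $U'$. Put that many of these levels into $V_l$. Then $\nu+c_{ll}1_{V_l}-\nu'$ sums to zero along each tower, so its Birkhoff sums are bounded. Since $U'\setminus V_l$ is nonempty, the induction can continue.
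\end{proof}

\begin{prop}\label{p:close}
Let $F$ be allowed on $Z_{i-1}$ and balanced on a multi-interval $K_0\subseteq O\setminus\Sigma_F$. There are a multi-interval $K'\subseteq K_0$, with $|K_0\setminus K'|_h$ as small as we wish, and an allowed $F'$ on $Z_i$ that has no spectrum in $K'$ and is balanced on $K'$.
\end{prop}

\begin{proof}
The hypotheses are open in $F$. We may therefore assume that $F$ depends on the $i$th coordinate through a finite clopen partition. Lemma~\ref{l:stair} and Proposition~\ref{p:patch} give $K'$ and a patch $a$ with no spectrum in $K'$.

For $E\in K'$, the charge of $a(\zeta,x)$ is continuous and integer-valued. It is thus independent of $x$, and hence $T$-invariant. By minimality, it is a constant $c(E)$.

Choose integers $q,q'$ such that $\delta=q\vartheta_i-q'$ is small and positive. Let $\omega_i$ denote the $i$th coordinate of $\pi\zeta$, and put
\[
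\mathcal X(\zeta)=\{x\in\R:q\omega_i+\delta x\in\Z\}.
\]
This is a progression with spacing $1/\delta$. It moves continuously with $\zeta$, and $\mathcal X(T\zeta)=\mathcal X(\zeta)-1$. The function
\[
G(\zeta)=F(\zeta)+\sum_{x\in\mathcal X(\zeta)}\big(a_0(\zeta,x)-F(\zeta)\big)
\]
is continuous. Its sequences are obtained from $\beta(\zeta)$ by inserting the patch at each point of $\mathcal X(\zeta)$.

For small $\delta$, the function $G$ is allowed, and by Lemma~\ref{l:add} its spectrum misses $K'$. Both statements hold with margins independent of $\delta$. The same lemma shows that $G$ is balanced on $K'$, because the charges inserted in $[0,n)$ add up to $c(E)\delta n+O(1)$.

For a cut pair, we have $\mathcal X(\zeta^\pm)=\delta^{-1}\Z$. If $|n|\le1/(2\delta)$, then $G(T^n\zeta^\pm)=a_n(\zeta^\pm,0)$, and these two values agree by consistency. For other $n$, we have $G(T^n\zeta^\pm)=a_0(T^n\zeta^\pm,x-n)$, where $x$ is a point of $\delta^{-1}\Z$ nearest to $n$. These two values are uniformly close for small $\delta$, since $a_0$ is uniformly continuous and $T^n\zeta^+$ is close to $T^n\zeta^-$.

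Thus the oscillation of $G$ on the fibers of $Z_{i-1}\to Z_i$ tends to zero with $\delta$. A partition of unity on $Z_i$ gives $F'\in C(Z_i,\A)$ whose pullback is uniformly within $o(1)$ of $G$. For small $\delta$, the segment from $G$ to this pullback consists of allowed functions with no spectrum in $K'$. Hence $F'$ is balanced on $K'$ as well.
\end{proof}

\subsection{Proofs of the Main Results}\label{ss:proofs}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:schr}]
\emph{Size of the spectrum.} Assume \eqref{eq:gauge}. For $\epsilon'>0$, the set $\{f:|\Sigma_f|_h<\epsilon'\}$ is open by compactness and (F1). We show that it is dense.

First let $\Omega=\T^d\times\Gamma$, and fix $f$, $\varepsilon$, and $\eta>0$. Proposition~\ref{p:cantor} gives an allowed $F$ on $Z_0$ with $|\Sigma_F|_h<\eta$. With $O'$ from Lemma~\ref{l:O}, choose a multi-interval $K_0\subseteq O'\setminus\Sigma_F$ with $|O'\setminus K_0|_h<2\eta$.

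Apply Lemma~\ref{l:balance} once and Proposition~\ref{p:close} $d$ times, losing content less than $\eta$ each time. We obtain an allowed $f'$ on $Z_d=\Omega$ and a multi-interval $K$ disjoint from $\Sigma_{f'}$. By Lemma~\ref{l:O},
\[
|\Sigma_{f'}|_h\le|O'\setminus K|_h<(d+3)\eta .
\]

Now let $\Omega$ be general. If all its characters have finite order, then $\Omega$ is a Cantor set, and Proposition~\ref{p:cantor} applies with $Z=\Omega$. Otherwise, approximate $f$ by a trigonometric polynomial. Its characters, together with one character of infinite order, generate a finitely generated group. The corresponding quotient of $\Omega$ has the form $\T^d\times\Gamma$ with $d\ge1$, and the previous case applies to it.

By Baire's theorem, $\mathcal H^h(\Sigma_f)=0$ for generic $f$. Applying this also to a gauge equal to $(\log t)^{-2}$ near $0$, we get zero Hausdorff dimension for generic $f$. By (F1), the spectrum is then a Cantor set. It has zero Lebesgue measure, so there is no absolutely continuous spectrum.

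\emph{Absence of eigenvalues.} This part follows the approach of \cite{BD,O}. Gordon's lemma (\cite{G}, and \cite{F} for CMV matrices) excludes eigenvalues if, for infinitely many $k$, there is an even $q\ge k$ with
\begin{equation}\label{eq:gordon}
\max_{-q<n\le q}|\alpha_{n+q}-\alpha_n|<k^{-q}.
\end{equation}
Let $\mathcal G_k$ consist of those $f$ for which, for some even $q\ge k$, the set of $\omega$ satisfying \eqref{eq:gordon} contains $0$ and has measure greater than $1-2^{-k}$. By inner regularity, $\mathcal G_k$ is open.

To see that it is dense, fix a large $l$. Choose an even $q\ge k$ such that $T^{jq}$ is close to the identity for all $0\le j\le l$. Take a Rokhlin tower of height $lq$, with compact base $B$ and measure greater than $1-2^{-k-1}$. After translating $B$, we may assume that $0$ lies in a middle level. Replace $f(T^{jq+n}b)$ by $f(T^nb)$ for $b\in B$, $0\le j<l$, and $0\le n<q$. Extend this small change to $\Omega$ by Tietze's theorem. The result lies in $\mathcal G_k$ if $l$ is large.

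For $f\in\bigcap_k\mathcal G_k$, Gordon's lemma applies at $\omega=0$. By the Borel--Cantelli lemma, it also applies at almost every $\omega$. This completes the proof of (a).

\emph{Optimality.} The density of states $\nu$ is a probability measure on $\Sigma_f$. It satisfies $\nu(I)\le C/\log(1/|I|)$ for all short intervals $I$; see \cite{CS} for Schr\"odinger operators and \cite{FO} for CMV matrices. If \eqref{eq:gauge} fails, then $\nu(I)\le C'h(|I|)$ for all short $I$. Hence $\mathcal H^h(\Sigma_f)\ge1/C'$, which proves (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ap}]
For fixed $k$, consider the condition $|\sigma(\alpha)|_h<1/k$, and the condition that \eqref{eq:gordon} holds for some even $q\ge k$. Both are open in $\alpha$. Every almost periodic sequence has the form $f(T^n0)$ for some infinite group $\Omega$, so the preceding proof shows that both are dense. Baire's theorem finishes the proof.
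\end{proof}

\end{document}
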